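\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inn}[1]{\langle#1\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{assumNR}{Assumption NR}
\numberwithin{equation}{section}

\begin{document}

\title[Rigidity for generic KdV equations]{Analytic reconstruction and rigidity of non-radiating solutions for generic KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
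\subjclass[2020]{35Q53, 35B53, 35B40, 35C08, 35A20}
\keywords{generalized KdV equation, Liouville theorem, inelastic collision, propagation of analyticity}

\begin{abstract}
We prove a Liouville theorem for large solutions of the generalized Korteweg--de Vries equation with a generic smooth nonlinearity: a nonzero solution which is bounded in $H^1$, travels to the right, and neither emits nor receives radiation is a soliton. In particular, all collisions of solitons are inelastic. We deduce that every bounded solution either vanishes asymptotically in each region $x>\veps t$, or converges locally to a soliton along a sequence of times.

The proof adapts the method of Laurent and Loyola, in which observability is used to reconstruct the high frequencies of a solution holomorphically from the low ones. We use it to show that, generically, the extrema of a localized solution keep a constant height. A monotonicity formula whose weight is the solution itself then gives the rigidity.
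\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article concerns the generalized Korteweg--de Vries equation
\begin{align}\label{gkdv}
\partial_t u+\partial_x\big(\partial_x^2u+f(u)\big)=0,\qquad (t,x)\in\R\times\R,
\end{align}
where $f$ is smooth and $f(0)=f'(0)=0$. Its solitons move to the right, while small waves move to the left. We ask three questions about solutions of arbitrary size.
\begin{enumerate}
\item \textbf{Liouville property}: if a solution moves to the right and exchanges no radiation with infinity, is it a soliton?
\item \textbf{Inelasticity}: does every collision of solitons produce radiation?
\item \textbf{Emergence of solitons}: if a solution carries mass to the right at a positive speed, does it contain a soliton?
\end{enumerate}
The first two properties fail for the integrable equations. For the other equations they are expected to hold, but have been proved only in special regimes. We show that all three hold for a generic $f$.

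\subsection{Main results on the generalized KdV equation}
A \emph{solution} on an interval $I$ is a real function $u\in L^\infty(I,H^1(\R))$ which satisfies \eqref{gkdv} in the sense of distributions. The bound in $H^1$ is part of the definition, and no growth condition is imposed on $f$. A \emph{soliton} is a solution $Q(x-ct)$ with $c>0$ and $Q\in H^1(\R)\setminus\{0\}$. We write $F(y)=\int_0^yf$.

Let $\F_\infty$ be the Fr\'echet space of $f\in C^\infty(\R,\R)$ with $f(0)=f'(0)=0$. For $1<s<\infty$, let $\F_s$ be the Gevrey space of those $f\in\F_\infty$ for which the seminorms
\[
\norm{f}_{s,j}=\sup_{k\geq0,\ |y|\leq j}\ j^k\,k!^{-s}\,|f^{(k)}(y)|,\qquad j\geq 1,
\]
are finite. It is also a Fr\'echet space. Polynomials are dense in each of these spaces. We fix $s\in[20,\infty]$ and put $\F=\F_s$.

The absence of outgoing and incoming radiation is expressed as follows.

\begin{assumNR}
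The solution $u$ is defined on $\R$, and for some $\eta>0$,
\[
\lim_{t\to+\infty}\norm{u(t)}_{L^2(x<\eta t)}=\lim_{t\to-\infty}\norm{u(t)}_{L^2(x>\eta t)}=0.
\]
\end{assumNR}

\begin{theorem}[Rigidity]\label{thm:main}
There is a dense $G_\delta$ subset $\G$ of $\F$ such that, for $f\in\G$, every nonzero solution of \eqref{gkdv} satisfying Assumption NR is a soliton.
\end{theorem}

Assumption NR holds in both situations below, so the first two questions are answered.

\begin{corollary}\label{cor:main}
Let $f\in\G$ and let $u\neq0$ be a solution on $\R$.
\begin{enumerate}
\item If $\{u(t,\cdot+x(t))\}_{t\in\R}$ is precompact in $L^2$ for some function $x(t)$ with $\liminf_{|t|\to\infty}x(t)/t>0$, then $u$ is a soliton. In particular, no breather moves to the right.
\item Suppose that $\norm{u(t)-\sum_{j=1}^{N_\pm}Q_j^\pm(\cdot-x_j^\pm(t))}_{L^2}\to0$ as $t\to\pm\infty$, where $Q_j^\pm\in H^1$ and $x_j^\pm(t)/t\to c_j^\pm>0$. Then $u$ is a single soliton. In particular, no collision is elastic, whatever the number and the speeds of the solitons.
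\end{enumerate}
\end{corollary}

The next result concerns all bounded solutions.

\begin{theorem}[Emergence of solitons]\label{thm:emergence}
Let $f\in\G$ and let $u$ be a solution on $[0,\infty)$. Then one of the following holds.
\begin{enumerate}
\item For every $\veps>0$, $\norm{u(t)}_{L^2(x>\veps t)}\to0$ as $t\to+\infty$.
\item There are a soliton $Q(x-ct)$ and sequences $t_n\to+\infty$, $x_n$ with $\liminf x_n/t_n>0$, such that $u(t_n,x_n+\cdot)\rightharpoonup Q$ weakly in $H^1$.
\end{enumerate}
\end{theorem}

The set $\G$ is also residual among the bounded perturbations of any given nonlinearity, such as $u^4$; see Remark \ref{rk:bounded}. Some exceptional set is necessary, since $u^2$ and $u^3$ have elastic collisions. We do not decide whether a given function belongs to $\G$, so the pure power $u^4$ remains open. We also do not prove soliton resolution at all times.

\subsubsection*{Literature overview on rigidity and collisions}
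The Liouville property was introduced by Martel and Merle, who proved it \emph{near a soliton}: first for the critical power \cite{MM00}, then for subcritical powers \cite{MM01} and for general nonlinearities \cite{MM08}. It is the basis of their results on asymptotic stability. Laurent and Martel \cite{LM03} showed that $L^2$-compact solutions of any size, moving to the right, are smooth and decay exponentially. Friederich \cite{Fr21} extended the rigidity to a neighborhood of a sum of solitons. Far from solitons, classification results rely on integrability, as does the theorem of Eckhaus and Schuur \cite{ES83} on the emergence of solitons for KdV. Virial identities exclude certain standing breathers \cite{MP19}. We refer to \cite{Ta09} for the place of these questions in the soliton resolution conjecture.

For the quartic equation, inelasticity is known when one soliton is much smaller than the other \cite{MM11a}, when the speeds are nearly equal \cite{MM11b}, and in an explicit range of speeds \cite{MM15}. Mu\~noz \cite{Mu10} treated general nonlinearities, for two small solitons of very different sizes.

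To our knowledge, neither the unrestricted Liouville property nor inelasticity at all speeds was known for any equation \eqref{gkdv} having solitons. Theorem \ref{thm:emergence} is an analogue of the result of Duyckaerts, Kenig and Merle \cite{DKM15} for the critical wave equation. The principle that a generic nonlinearity forces radiation is familiar for small oscillations of the Klein--Gordon equation \cite{SW99,GGSZ25}.

\subsection{An analytic approximation result}
Laurent and Loyola \cite{LL24}, building on Hale and Raugel \cite{HR03}, proved that a solution whose observation vanishes is analytic in time. They use linear observability to write the high frequencies as a holomorphic function of the low ones, and apply this to the translates of the solution. See \cite{Lo25,LL26} for later developments. Section \ref{s:rec} follows their argument, with three changes. The observation is made in $|x|\geq R$, where the solution is small but not zero. We translate in space. Finally, we allow a source which is not analytic, and keep track of its size.

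\begin{theorem}\label{thm:approx}
Let $f_0$ be a real polynomial with $f_0(0)=0$, and let $\alpha,B>0$. There are constants $c_0,C_m>0$ with the following property. Let $u$ and $g$ be real functions on $[-1,1]\times\R$ such that
\[
\partial_tu+\partial_x\big(\partial_x^2u+f_0(u)+g\big)=0,\qquad \sup_t\norm{\cosh(\alpha x)u(t)}_{H^3}\leq B .
\]
Then for each $R\geq1$ we can write $u=u^\flat+w$, where $u^\flat(t,\cdot)$ is real on $\R$ and holomorphic near $\{|\Im x|\leq c_0/R\}$, and for all $m\geq0$, $|t|\leq1$ and $|y|\leq c_0/R$,
\[
\norm{\inn{x}^mu^\flat(t,\cdot+iy)}_{H^1}\leq C_mR^m,\qquad
\norm{\inn{x}^mw(t)}_{H^1}\leq C_mR^m\big(e^{-c_0R}+\norm{g}_{L^\infty H^2}\big).
\]
\end{theorem}

We apply this with $g=\veps h(u)$, where $h$ is a narrow bump at a level $\ell$. When an extremum of $u(t,\cdot)$ crosses this level, $g$ emits a fast wave. By Theorem \ref{thm:approx}, the polynomial part of the nonlinearity cannot cancel it, and this contradicts the localization of $u$. A Baire argument then gives the following statement.

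\begin{theorem}\label{thm:height}
There is a dense $G_\delta$ subset $\G$ of $\F$ with the following property. Let $f\in\G$, and let $u$ be a solution on $\R$ with $e^{\alpha|x|}u\in L^\infty_{\rm loc}(\R,L^2)$ for some $\alpha>0$. Then $u$ is smooth, and at every point
\begin{align}\label{P}
u\neq0,\quad u_x=0,\quad u_{xx}\neq0\qquad\Longrightarrow\qquad u_t=0 .
\end{align}
\end{theorem}

This is the set $\G$ of Theorem \ref{thm:main}. The passage from \eqref{P} to rigidity works for every $f$. It uses the almost monotonicity of the mass from \cite{MM00,MM01} and the dual variable $u_{xx}+f(u)-cu$ from \cite{Ma06,MM08}. Those works build their virial weights from a soliton. Here no soliton is known to be nearby, and \eqref{P} allows us to use $u$ itself as the weight.

\subsection{Outline of the article}
Section \ref{s:rec} proves Theorem \ref{thm:approx}, and Section \ref{s:gen} applies it to prove Theorem \ref{thm:height}. Theorems \ref{thm:main} and \ref{thm:emergence} are proved in Sections \ref{s:rig} and \ref{s:em}. The Appendix states the results on oscillatory integrals and unique continuation that we quote.

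\section{Analytic reconstruction for localized solutions}\label{s:rec}

A linear wave of frequency $N$ leaves an interval of length $R$ in time $R/N^2$. For a solution supported in such an interval, the high frequencies are therefore determined by the nonlinear term, with a gain of $R/N$. A contraction expresses them in terms of the low frequencies, and the low frequencies are entire functions of $x$.

Fix an even $\chi\in C_c^\infty((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$. We write
\[
P_N=\chi(D/N),\qquad Q_N=I-P_N,\qquad S(t)=e^{-t\partial_x^3},\qquad \theta=\chi(\cdot/3R).
\]

\subsection{Linear observability at high frequency}

\begin{lemma}\label{lm:obs}
For $N\geq R\geq1$,
\[
\norm{\theta S(\pm1)Q_N\theta}_{\mathcal L(H^1)}+\int_\R\norm{\theta S(t)Q_N\partial_x\theta}_{\mathcal L(H^1)}\,dt\leq C\frac RN .
\]
\end{lemma}

\begin{proof}
Write $Q_N=\sum_\mu m(D/\mu)$, where $m=\chi(\cdot/2)-\chi$ and $\mu=N,2N,4N,\dots$. If $\phi_1,\phi_2$ are supported in $[-6R,6R]$, then $\norm{\partial_\xi^j\widehat\phi_i}_{L^2}\leq(6R)^j\norm{\widehat\phi_i}_{L^2}$. Integrating by parts twice in $\int e^{it\xi^3}m(\xi/\mu)\widehat\phi_1\overline{\widehat\phi_2}\,d\xi$, we get
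\[
|\inn{S(t)m(D/\mu)\phi_1,\phi_2}|\leq C\inn{t\mu^2/R}^{-2}\norm{\phi_1}_{L^2}\norm{\phi_2}_{L^2}.
\]
Inserting $\partial_x$ costs a factor $\mu$. The multipliers commute with $\partial_x$, so the same bounds hold in $H^1$. The two terms of the lemma are thus at most $C\sum_\mu R^2\mu^{-4}$ and $C\sum_\mu R\mu^{-1}$.
\end{proof}

\subsection{The reconstruction operator}
Let $Y$ be the Banach space of bounded measurable maps from $[-1,1]$ to $H^1(\R,\mathbb C)$, with the supremum norm. Pointwise multiplication is continuous on $Y$.

\begin{proposition}\label{prop:rec}
Let $B_1>0$. There is $C_*\geq 1$ such that the following holds for $R\geq1$ and $N=C_*R$. There is a holomorphic map $\mathcal R$ from $\{\norm V_Y<B_1\}$ to $\{\norm Z_Y\leq2B_1\}$, preserving real functions, such that:
\begin{enumerate}
\item $\mathcal R(V)-V$ is supported in $|x|\leq6R$;
\item if $z$ is supported in $|x|\leq3R$, $\norm z_Y<B_1$, $\norm{\theta P_Nz}_Y<B_1$ and $z_t+z_{xxx}+f_0(z)_x=r$, then
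\[
\norm{z-\mathcal R(\theta P_Nz)}_Y\leq C\norm r_{L^\infty H^1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $t\in[-1,1]$ put $t'=t-1$ if $t\geq0$, and $t'=t+1$ if $t<0$. Define
\[
\mathcal K(Z)(t)=\theta S(t-t')Q_N\theta Z(t')-\int_{t'}^t\theta S(t-\tau)Q_N\partial_x\big(\theta f_0(Z(\tau))\big)\,d\tau .
\]
This is a polynomial map of $Y$, with $\mathcal K(0)=0$. By Lemma \ref{lm:obs}, its Lipschitz constant on the ball of radius $2B_1$ is at most $CR/N$, which is less than $1/2$ for large $C_*$. Let $\mathcal R(V)$ be the fixed point of $Z\mapsto V+\mathcal K(Z)$ in this ball. It is the uniform limit of the iterates, hence holomorphic in $V$. Property (1) is clear.

For $z$ as in (2) we have $\theta z=z$ and $\theta f_0(z)=f_0(z)$. Duhamel's formula for $Q_Nz$ between $t'$ and $t$ gives $z=\theta P_Nz+\mathcal K(z)+r_1$, with $\norm{r_1}_Y\leq C\norm r_{L^\infty H^1}$. Subtracting the equation of $\mathcal R(\theta P_Nz)$ proves (2).
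\end{proof}

\subsection{Approximation by an analytic function}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The function $z=\chi(\cdot/R)u$ solves $z_t+z_{xxx}+f_0(z)_x=r$. Here $r$ is the sum of $-\chi(\cdot/R)g_x$ and of terms supported in $R\leq|x|\leq2R$, so that
\[
\norm r_{L^\infty H^1}\leq C\big(e^{-\alpha R}+\norm g_{L^\infty H^2}\big).
\]
The map $V(\zeta)=\theta\,(P_Nz)(\cdot,\cdot+\zeta)$ is entire with values in $Y$. It is bounded by $C\norm z_Y$ for $|\Im\zeta|\leq1/N$, since $|e^{i\zeta\xi}\chi(\xi/N)|\leq e^2$ there. Choose $B_1$ larger than these bounds and than $\norm z_Y$, independently of $R$, and put $Z(\zeta)=\mathcal R(V(\zeta))$. Then $Z$ is holomorphic and bounded for $|\Im\zeta|<1/N$, and $Z(\zeta)$ is supported in $|x|\leq6R$. For real $\zeta$ with $|\zeta|\leq R$, the translate $z^\zeta=z(\cdot,\cdot+\zeta)$ satisfies the hypotheses of Proposition \ref{prop:rec}(2). Hence
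\begin{align}\label{zZ}
\norm{z^\zeta-Z(\zeta)}_Y\leq C\norm r_{L^\infty H^1},\qquad -R\leq\zeta\leq R.
\end{align}
Let $\gamma(\zeta)=\pi^{-1/2}e^{-\zeta^2}$ and define $u^\flat(t,x)=\int_\R Z(\zeta)(t,x-\zeta)\gamma(\zeta)\,d\zeta$. For real $\beta$,
\[
u^\flat(t,x+\beta)=\int_\R Z(\zeta+\beta)(t,x-\zeta)\gamma(\zeta+\beta)\,d\zeta .
\]
The right-hand side is holomorphic in $\beta$ for $|\Im\beta|<1/N$. This gives the extension of $u^\flat$ and its bounds. Finally,
\[
w=(u-z)+\int_\R\big(z^\zeta-Z(\zeta)\big)(t,x-\zeta)\gamma(\zeta)\,d\zeta .
\]
We estimate $u-z$ by the decay of $u$, the part $|\zeta|\leq R$ by \eqref{zZ}, and the part $|\zeta|>R$ by the decay of $\gamma$.
\end{proof}

\section{Application to generic nonlinearities}\label{s:gen}

The goal of this section is Theorem \ref{thm:height}.

\subsection{Notation and preliminaries}
Solutions are bounded and H\"older continuous, since $u_t\in L^\infty H^{-2}$. Put
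\[
J(u)=uf(u)-F(u)-\tfrac32u_x^2 .
\]
Mollifying the equation in $x$ gives Kato's identity \cite{Ka83}, for any weight $\psi(t,x)$ which is bounded together with its derivatives:
\begin{align}\label{kato}
\frac d{dt}\int\frac{u^2}2\psi\,dx=\int J(u)\psi_x\,dx+\int\frac{u^2}2(\psi_t+\psi_{xxx})\,dx .
\end{align}
In particular the $L^2$ norm is conserved. We will often use that $u(-t,-x)$ is also a solution. The next lemma is a form of Kato's smoothing effect; see also \cite{LM03}.

\begin{lemma}\label{lm:smooth}
Let $u$ be a solution on $[-2,2]$ such that
\begin{align}\label{A}
\sup_{|t|\leq2}\big(\norm{u(t)}_{H^1}+\norm{e^{|x|/n}u(t)}_{L^2}\big)\leq n .
\end{align}
Then all derivatives of $\cosh(x/n)u$ are bounded in $L^\infty([-1,1],L^2)$. The bounds are uniform for $f$ in a bounded subset of $\F_\infty$.
\end{lemma}

\begin{proof}
Let $\alpha=1/n$ and $f_1(y)=f(y)/y$. The function $z=e^{\alpha x}u$ solves
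\[
z_t+(\partial_x-\alpha)^3z=-(\partial_x-\alpha)(f_1(u)z).
\]
The linear semigroup has a symbol of modulus $e^{(\alpha^3-3\alpha\xi^2)t}$, so it maps $H^{p-1}$ to $H^{p+1/2}$ with norm $O(t^{-3/4})$. Let $p\geq0$, and suppose that $z$ is bounded in $H^p$ and $u$ in $H^{\max(p,1)}$ on some interval. Then $f_1(u)z$ is bounded in $H^p$, and Duhamel's formula bounds $z$ in $H^{p+1/2}$ away from the left endpoint. By symmetry the same holds for $e^{-\alpha x}u$ away from the right endpoint. Together these bound $u$ in $H^{p+1/2}$ on any smaller interval. We iterate from $p=0$, and recover the time derivatives from the equation.
\end{proof}

For $n\geq1$, $\ell\in\mathbb Q\setminus\{0\}$ and $k\in\{2,3\}$, let $D(n,\ell,k)$ be the set of $f\in\F$ for which some solution on $[-2,2]$ satisfies \eqref{A} and
\begin{align}
&|u-\ell|+|u_t|+|u_x|\geq1/n\quad\text{on }\{0\}\times\R,\label{B}\\
&u(0,x_*)=\ell\ \text{ and }\ \partial_x^ju(0,x_*)=0\ \text{ for }1\leq j<k,\quad\text{for some }x_*\in\R.\label{C}
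\end{align}
These sets are closed. Indeed, by Lemma \ref{lm:smooth} the points $x_*$ stay bounded along a convergent sequence of nonlinearities, and a subsequence of the solutions converges to a solution, smoothly on $[-1,1]\times\R$. We will prove that they have empty interior.

Fix $\varphi\in C_c^\infty((-1,1))$ with $\int\varphi=1$ and $|\varphi^{(j)}|\leq C^{j+1}j!^2$. Given a polynomial $f_0\in\F$ and a large parameter $\ld$, put
\begin{align}\label{pert}
\sigma=\ld^5,\qquad \veps=e^{-\ld^{1/3}},\qquad h_\ld(y)=\varphi(\sigma(y-\ell)),\qquad f_\ld=f_0+\veps h_\ld .
\end{align}
Then $f_\ld\to f_0$ in $\F$ as $\ld\to\infty$. This is clear for $s=\infty$. For $s<\infty$ we have $\norm{h_\ld}_{s,j}\leq C\exp(C_j\sigma^{1/(s-2)})$, and $5/(s-2)<1/3$.

\subsection{The wave emitted from a level set}
Below, $\delta(u-\ell)$ denotes arc length on $\{u=\ell\}$ divided by $|\nabla u|$, where $\nabla=(\partial_t,\partial_x)$.

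\begin{lemma}\label{lm:emit}
Let $u=u_\ld$ be solutions for $f_\ld$ satisfying \eqref{A}, along a sequence $\ld\to\infty$. Let $\rho\in C_c^\infty((-1,1))$. Assume that for some $c_1>0$ we have $|\nabla u|\geq c_1$ whenever $|u-\ell|\leq c_1$ and $t\in\supp\rho$. Then there are functions $b=b_{\ld,\xi}$, bounded in $C^\infty(\R^2)$ and supported in $\supp\rho\times\R$, such that
\begin{align}\label{emit}
\iint\delta(u-\ell)\,e^{i(\xi x+\xi^3t)}\big(\rho(t)+\xi^{-1}b\big)\,dx\,dt=O(\ld^{-2}),\qquad\text{uniformly for }\xi\in[\ld,2\ld].
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1. A test function.} By Lemma \ref{lm:smooth}, $V=f_0'(u)$ and all its derivatives are bounded uniformly in $\ld$. Let $L=\partial_t+\partial_x^3+V\partial_x$. Then
\[
e^{-i(\xi x+\xi^3t)}L\big(e^{i(\xi x+\xi^3t)}A\big)=-3\xi^2A_x+i\xi(3\partial_x^2+V)A+LA .
\]
Take $M=40$ and $A=\sum_{j=0}^M\xi^{-j}A_j$, where $A_{-1}=0$, $A_0=\rho(t)$ and
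\[
3\partial_xA_j=i(3\partial_x^2+V)A_{j-1}+LA_{j-2},\qquad A_j(t,0)=0\qquad(j\geq1).
\]
Each $A_j$ is supported in $\supp\rho\times\R$ and is $O(\inn x^j)$ with all its derivatives. Let $\Phi=e^{i(\xi x+\xi^3t)}P_{\ld/4}A$. Since $A-P_{\ld/4}A=O(\ld^{-\infty}\inn x^M)$ with all its derivatives,
\begin{align}\label{LPhi}
|L\Phi|\leq C\ld^{1-M}\inn x^M .
\end{align}
The spatial frequencies of $P_{\ld/4}A$ lie in $[-\ld/2,\ld/2]$. So $\Phi$ is entire in $x$, and by the Paley--Wiener bound for the kernel of $P_{\ld/4}$,
\begin{align}\label{Phic}
\big(|\Phi_t|+|\Phi_x|+|\Phi_{xxx}|\big)(t,x+iy)\leq C\ld^3e^{-\ld y/2}\inn x^M,\qquad 0\leq y\leq1 .
\end{align}

\emph{Step 2. The polynomial part is negligible.} Apply Theorem \ref{thm:approx} with $g=\veps h_\ld(u)$ and $R=\ld^{1/2}$. We have $\norm g_{L^\infty H^2}\leq C\veps\ld^{10}$ and $e^{-c_0R}\leq\veps$. Therefore
\begin{align}\label{w}
\norm{\inn x^{M+1}w}_{L^\infty H^1}\leq C\veps\ld^{10+(M+1)/2}.
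\end{align}
Moreover $f_0(u)=f_0(u^\flat)+Vw+O(w^2)$. Testing the equation against $\Phi$ gives
\[
-\iint g\,\Phi_x=\iint\big(u^\flat(\Phi_t+\Phi_{xxx})+f_0(u^\flat)\Phi_x\big)+\iint w\,L\Phi+O\Big(\ld\iint\inn x^Mw^2\Big).
\]
In the first integral on the right we move the contour to $\Im x=c_0/R$. By \eqref{Phic}, it is $O(\ld^Ce^{-c_0\sqrt\ld/2})$. The second is $O(\veps\ld^{-8})$ by \eqref{LPhi} and \eqref{w}. The last term is $O(\veps^2\ld^C)$. Hence $\iint g\Phi_x=O(\veps\ld^{-8})$.

\emph{Step 3. Passage to the level set.} Define $b$ by $A+A_x/(i\xi)=\rho+\xi^{-1}b$. The support of $h_\ld(u)$ is bounded uniformly in $\ld$. Dividing the conclusion of Step 2 by $i\xi\veps/\sigma$, we get
\[
\int\sigma\varphi(\sigma(y-\ell))\,I(y)\,dy=O(\ld^{-4}),
\]
where $I(y)$ is the left-hand side of \eqref{emit} with $y$ in place of $\ell$. The lower bound on $|\nabla u|$ gives $|I'(y)|\leq C\ld^3$ near $\ell$. Thus $I(\ell)=O(\ld^{-4}+\ld^3/\sigma)=O(\ld^{-2})$.
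\end{proof}

\subsection{An extremum crossing the level must radiate}
The equation limits the degeneracy of critical points:
\begin{align}\label{order}
u_x=0\quad\Longrightarrow\quad u_{xxx}=-u_t .
\end{align}
Near a point where $u_x=0$ and $u_t\neq0$, the level set is thus a graph $t=T(x)$, and at this point $T'=0$ and either $T''\neq0$, or $T''=0$ and $T'''=1$. We say that the point has order $2$ or $3$ accordingly.

\begin{proposition}\label{prop:nowhere}
The sets $D(n,\ell,3)$ and $D(n,\ell,2)$ have empty interior.
\end{proposition}

\begin{proof}
We treat $k=3$ first, then $k=2$. Suppose that $D(n,\ell,k)$ has an interior point. Then its interior contains a polynomial $f_0$. When $k=2$, we may choose $f_0\notin D(n,\ell,3)$, by the first case. For large $\ld$ there is a solution $u_\ld$ for $f_\ld$ which satisfies \eqref{A}, \eqref{B} and \eqref{C} at some point $x_\ld$. Along a subsequence, $x_\ld$ converges, and $u_\ld$ converges to a solution $u_\infty$ for $f_0$, smoothly on $[-1,1]\times\R$.

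\emph{Step 1. Decomposition of the level set.} By \eqref{B}, \eqref{order} and the decay, $u_\infty(0,\cdot)$ takes the value $\ell$ at finitely many points. Each of them is either transversal, that is $\partial_xu_\infty\neq0$, or has order at most $k$. For $k=2$ this uses $f_0\notin D(n,\ell,3)$.

Choose small disjoint neighborhoods of these points, and then $\rho$ with $\rho(0)=1$ and sufficiently small support. For large $\ld$, Lemma \ref{lm:emit} applies. The set $\{u_\ld=\ell,\ t\in\supp\rho\}$ consists of one piece in each neighborhood, and the corresponding integrals in \eqref{emit} have compactly supported, uniformly smooth amplitudes.

A transversal piece lies on a graph $x=X(t)$. Its phase $\xi^3t+\xi X(t)$ is nonstationary, so it contributes $O(\ld^{-\infty})$. A piece of order $k'\leq k$ lies on a graph $t=T(x)$ with $|T^{(k')}|$ bounded below. By \eqref{vdc}, the term $\xi^{-1}b$ contributes $O(\ld^{-1-3/k})$ there. Hence \eqref{emit} gives
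\begin{align}\label{sum}
\sum_jI_j(\xi)=o(\ld^{-3/k}),\qquad I_j(\xi)=\int e^{i(\xi(x-x_\ld)+\xi^3T_j(x))}\beta_j(x)\,dx ,
\end{align}
where $\beta_j=\rho/|\partial_tu_\ld|$ on the graph, and the sum is over the pieces which are not transversal. Let $j=0$ be the piece containing $(0,x_\ld)$.

\emph{Step 2. The main piece.} We claim that
\begin{align}\label{mainpiece}
I_0(\xi)=\xi^{-3/k}(\gamma_0+o(1))\quad\text{uniformly on }[\ld,2\ld],\qquad\text{with }\gamma_0\neq0 .
\end{align}
Note that $T_0(x_\ld)=T_0'(x_\ld)=0$. If $k=2$, we use stationary phase for the phase $T_0(x)+\xi^{-2}(x-x_\ld)$, with large parameter $\xi^3$. Its critical value is $O(\xi^{-4})$, and the claim follows.

If $k=3$, then also $T_0''(x_\ld)=0$ and $T_0'''(x_\ld)=1$, and we may assume $T_0'''\geq1/2$ on the piece. In the variable $y=\xi(x-x_\ld)$, the phase is $y+y^3/6+O(y^4/\xi)$. Its derivative is at least $1+y^2/4$ and its second derivative is $O(|y|)$. One integration by parts bounds the contribution of $|y|>K$ to $\xi I_0$ by $O(K^{-2})$. So $\xi I_0$ converges to a nonzero multiple of
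\[
\int e^{i(y+y^3/6)}\,dy=2^{4/3}\pi\,\mathrm{Ai}(2^{1/3})>0 .
\]

\emph{Step 3. The other pieces.} Fix a nonzero $\kappa\in C_c^\infty((1,2))$ with $\kappa\geq0$. We claim that
\begin{align}\label{others}
\int\kappa(\tau)I_j(\ld\tau)\,d\tau=o(\ld^{-3/k}),\qquad j\neq0 .
\end{align}
On these pieces $|x-x_\ld|$ is bounded above and away from zero.

Suppose that the piece has order $2$, and let $(t_j,y_j)$ be its point where $T_j'=0$. Stationary phase gives
\[
I_j(\xi)=\xi^{-3/2}\big(\gamma_je^{i(\xi(y_j-x_\ld)+\xi^3t_j)}+o(1)\big).
\]
By \eqref{cubic}, the average in \eqref{others} is $o(\ld^{-3/2})$, which suffices for both values of $k$.

Suppose that the piece has order $3$, so that $k=3$. We integrate first in $\tau$. By \eqref{cubic}, the inner integral is always $O(\ld^{-1/2})$, and it is $O(\ld^{-\infty})$ unless $|T_j(x)|\leq C\ld^{-2}$. By \eqref{vdc}, this last set has measure $O(\ld^{-2/3})$. The total is $O(\ld^{-7/6})=o(\ld^{-1})$.

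Averaging \eqref{sum} against $\kappa$ and using \eqref{mainpiece} and \eqref{others}, we obtain $\gamma_0=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let $\G$ be the complement of $\bigcup_{n,\ell}D(n,\ell,2)$. By Baire's theorem it is a dense $G_\delta$. Let $f$ and $u$ be as in the statement. Lemma \ref{lm:smooth} shows that $u$ is smooth.

Suppose that \eqref{P} fails at $(t_0,x_0)$. By the implicit function theorem, there is a curve $x(t)$ of critical points of $u(t,\cdot)$ through this point, and $\frac d{dt}u(t,x(t))=u_t\neq0$. So $u$ takes on this curve all values close to $u(t_0,x_0)$. The set
\[
\{|t-t_0|\leq1,\ |u|\geq|u(t_0,x_0)|/2\}
\]
is compact. By Sard's theorem, the critical values of $u:\R^2\to\R$ on it form a closed null set. We can therefore choose $t_1$ close to $t_0$ such that $\ell=u(t_1,x(t_1))$ is rational, nonzero and outside this null set. Then $u(t_1+\cdot,\cdot)$ satisfies \eqref{A}, \eqref{B} and \eqref{C} with $k=2$, for large $n$. This contradicts $f\in\G$.
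\end{proof}

\begin{remark}\label{rk:bounded}
Fix $f_*\in\F_\infty$, and consider the affine space of $f\in\F_\infty$ such that $f-f_*$ is bounded with all its derivatives, with its natural topology. The set $\G$ obtained for $s=\infty$ is also a dense $G_\delta$ in this space. Indeed, membership in $D(n,\ell,2)$ depends only on the values of $f$ on $[-n,n]$. So if $\tilde f\notin D(n,\ell,2)$ is close to $f$ in $\F_\infty$, then $f+\chi(\cdot/n)(\tilde f-f)$ is close to $f$ in the affine space and lies outside $D(n,\ell,2)$.
\end{remark}

\section{Rigidity of non-radiating solutions}\label{s:rig}

Throughout this section, $f\in\G$ and $u\neq0$ satisfies Assumption NR.

\subsection{Exponential decay}
The next lemma is the monotonicity argument of Martel and Merle.

\begin{lemma}\label{lm:mono}
There are $\delta,K,C>0$ such that the following holds. If $|u(t,x)|\leq\delta$ whenever $t\geq t_0$ and $x\leq y_0+\eta(t-t_0)/2$, then
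\[
\int_{x<y_0-R}u(t_0,x)^2\,dx\leq Ce^{-R/K}\qquad\text{for all }R\geq0 .
\]
\end{lemma}

\begin{proof}
Let $K^2=8/\eta$ and $\psi(x)=\arctan(e^{-x/K})$. Then $\psi'<0$, $|\psi'|\leq Ce^{-|x|/K}$ and $|\psi'''|\leq K^{-2}|\psi'|$. Choose $\delta$ so that $|yf(y)-F(y)|\leq\eta y^2/16$ for $|y|\leq\delta$. With $y(t)=y_0-R+\eta(t-t_0)/4$, identity \eqref{kato} gives
\[
\frac d{dt}\int\frac{u^2}2\psi(x-y(t))\geq\int\Big(\frac\eta{16}u^2-|uf(u)-F(u)|\Big)|\psi'(x-y(t))|\geq-Ce^{-(R+\eta(t-t_0)/4)/K}.
\]
We integrate over $[t_0,\infty)$. The weighted mass tends to zero at $+\infty$, by Assumption NR.
\end{proof}

Assumption NR and the $H^1$ bound imply that
\begin{align}\label{small}
\norm{u(t)}_{L^\infty(x<\eta t)}\to0\qquad\text{as }t\to+\infty .
\end{align}
Let $0<\alpha<1/(2K)$. Lemma \ref{lm:mono} gives $e^{-\alpha x}u(t)\in L^2$ for large $t$, and by symmetry $e^{\alpha x}u(-t)\in L^2$. Apply \eqref{kato} with the weights $e^{2\alpha x}/(1+\nu e^{2\alpha x})$ and let $\nu\to0$. Gronwall's lemma shows that the decay on the right propagates forward in time. By symmetry, the decay on the left propagates backward.

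Hence Theorem \ref{thm:height} and Lemma \ref{lm:smooth} apply. The solution is smooth, satisfies \eqref{P}, and decays exponentially with all its derivatives, locally uniformly in time. These are the only consequences of $f\in\G$ that we will use.

\subsection{Level curves and crests}
Call $\ell$ \emph{regular} if it is nonzero and is not a critical value of $u:\R^2\to\R$. Almost every $\ell$ is regular. For such $\ell$, the set $\{u=\ell\}$ is a closed one-dimensional submanifold of $\R^2$, which is bounded over bounded time intervals. By \eqref{P} and \eqref{order}, its points with $u_x=0$ have order $3$. So $t$ is strictly monotone on each component, and $u(t,\cdot)-\ell$ changes sign across it.

The level set is therefore a finite union of smooth curves, each of which is the graph of a continuous function $x=X(t)$ defined on all of $\R$. We call them \emph{level curves}. A level curve is either increasing or decreasing, according to the sign change of $u(t,\cdot)-\ell$ across it, and this type does not depend on $t$. Distinct level curves never meet, so their order does not depend on $t$ either.

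For $c\in\R$ we set
\[
W(y)=\frac c2y^2-F(y),\qquad v=u_{xx}-W'(u),\qquad e=\frac{u_x^2}2+W(u),\qquad q=\frac{u_x^2}2-W(u).
\]
Direct computation gives
\begin{align}\label{laws}
u_t+cu_x=-v_x,\qquad q_x=u_xv,\qquad e_t+\Big(ce+u_xv_x-\frac{v^2}2\Big)_x=0,
\end{align}
and
\begin{align}\label{mass}
\Big(\frac{u^2}2\Big)_t+\Big(\frac c2u^2+uv-q\Big)_x=0 .
\end{align}

\begin{lemma}\label{lm:crest}
Let $X_j$ be level curves at regular levels $\ell_j\to a\neq0$. Assume that $X_j(t)\to X(t)$ and $u_x(t,X(t))=0$ for every $t$. Take $c=2F(a)/a^2$. Then $\E(t)=\int_{-\infty}^{X(t)}e\,dx$ is nondecreasing, and $c\geq\eta$.
\end{lemma}

\begin{proof}
The choice of $c$ gives $W(a)=0$, so $q=0$ on $X$. The curves $X_j$ are uniformly bounded on bounded time intervals. Along them $du=0$, that is $u_x(dx-c\,dt)=v_x\,dt$. Stokes' formula applied to \eqref{laws} and \eqref{mass} gives
\begin{align*}
\Big[\int_{-\infty}^{X_j}e\,dx\Big]_{t_1}^{t_2}&=W(\ell_j)\big[X_j-ct\big]_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}(v^2-u_xv_x)(t,X_j(t))\,dt,\\
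\Big[\int_{-\infty}^{X_j}\frac{u^2}2dx\Big]_{t_1}^{t_2}&=\frac{\ell_j^2}2\big[X_j-ct\big]_{t_1}^{t_2}-\int_{t_1}^{t_2}(\ell_jv-q)(t,X_j(t))\,dt .
\end{align*}
We let $j\to\infty$, using dominated convergence. The first identity becomes
\[
\E(t_2)-\E(t_1)=\frac12\int_{t_1}^{t_2}v(t,X(t))^2\,dt .
\]
So $\E$ is nondecreasing. Since $\E$ is bounded, $v(t,X(t))\in L^2(\R)$. The second identity then gives $X(t)=ct+O(\inn t^{1/2})$. As $u(t,X(t))=a$, \eqref{small} forces $X(t)\geq\eta t$ for large $t$. Hence $c\geq\eta$.
\end{proof}

Since $F(a)=O(a^3)$, there is $\delta_0>0$ such that $|a|\geq\delta_0$ in the situation of Lemma \ref{lm:crest}.

\begin{lemma}\label{lm:flank}
There are $a\neq0$ and a function $X:\R\to\R$ as in Lemma \ref{lm:crest}, such that $u(t,\cdot)$ is monotone on $(-\infty,X(t)]$ for every $t$.
\end{lemma}

\begin{proof}
Let $\ell>0$ be regular. A component of $\{u>\ell\}$ is the strip between two level curves. The maximum $a'$ of $u(t,\cdot)$ on this strip is the supremum of the regular levels having a curve inside it, so it does not depend on $t$. Take the leftmost such curves, at levels $\ell_j\uparrow a'$. They converge to the leftmost maximum point in the strip, and Lemma \ref{lm:crest} shows that $a'\geq\delta_0$. The same argument applies to negative levels.

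In particular, $|u(0,\cdot)|$ takes the value $\delta_0/2$. Let $x_1$ be the leftmost point where it does so. We assume $u(0,x_1)>0$, the other case being symmetric. There is no decreasing level curve to the left of $x_1$. Indeed, such a curve would bound a component on which $|u|\leq\delta_0/2$.

Call a regular value $\ell>0$ of $u$ \emph{admissible} if it is attained, and if there is no decreasing level curve to the left of its leftmost curve $X_\ell$. Regular levels are dense. So, for any fixed $t$, this is equivalent to $u(t,\cdot)$ being nondecreasing on $(-\infty,X_\ell(t)]$. All regular levels in $(0,\delta_0/2)$ are admissible.

Let $a$ be the supremum of the admissible levels, and let $X=\lim_{\ell\uparrow a}X_\ell$. Then $u(t,X(t))=a$ and $u_x(t,X(t))\geq0$. If $u_x(t,X(t))$ were positive for some $t$, slightly larger regular levels would be admissible. So it vanishes for all $t$.
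\end{proof}

\subsection{A monotonicity formula on the left flank}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $a$, $X$ and $X_\ell$ from Lemma \ref{lm:flank}, with $a>0$, and put $c=2F(a)/a^2\geq\eta$. We call $(-\infty,X(t))$ the flank. On it, $0\leq u\leq a$ and $u_x\geq0$.

\emph{Step 1. Finite dissipation.} Let $\ell$ be admissible. The weight $\ell-u$ vanishes on $X_\ell$. From \eqref{laws} and an integration by parts we get, in integrated form,
\[
\frac d{dt}\int_{-\infty}^{X_\ell}(\ell-u)e\,dx=-\int_{-\infty}^{X_\ell}\Big(qv_x-\frac{u_xv^2}2\Big)dx=\frac32\int_{-\infty}^{X_\ell}u_xv^2\,dx-(qv)(t,X_\ell(t)).
\]
Let $\ell\uparrow a$. The last term disappears, because $q=0$ on $X$. The quantity being differentiated is bounded, by the $H^1$ bound. Thus
\begin{align}\label{diss}
\mathcal D(t):=\int_{-\infty}^{X(t)}u_xv^2\,dx\ \in\ L^1(\R).
\end{align}
By \eqref{laws} and the Cauchy--Schwarz inequality,
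\begin{align}\label{q}
\sup_{x\leq X(t)}|q|\leq\int_{-\infty}^{X(t)}u_x|v|\,dx\leq(a\mathcal D(t))^{1/2}.
\end{align}

\emph{Step 2. No mass is left behind on the flank.} Take $\delta<a$ for which Lemma \ref{lm:mono} holds. Let $G$ be smooth and nonincreasing, with $G=1$ on $(-\infty,\delta/2]$ and $G=0$ on $[\delta,\infty)$. Define
\[
Y(t)=\int_\R\big(G(u)\mathbf 1_{x<X(t)}-\mathbf 1_{x<0}\big)\,dx .
\]
Then $Y(t)$ lies on the flank, and $\delta/2\leq u(t,Y(t))\leq\delta$. By \eqref{laws},
\[
Y'=\int_{-\infty}^XG'(u)u_t\,dx=c+\int_{-\infty}^XG''(u)u_xv\,dx .
\]
So $Y'-c\in L^2(\R)$, by \eqref{diss} and \eqref{q}. It follows that $Y(t)\geq Y(t_0)+\eta(t-t_0)/2-C$ for all $t\geq t_0$, with $C$ independent of $t_0$. Lemma \ref{lm:mono} now gives $\int_{x<Y(t)-R}u^2\leq Ce^{-R/K}$ for every $t$. For $\delta'<\delta/2$, the part of the flank where $u<\delta'$ lies to the left of $Y(t)$, and so carries mass at most $Ce^{-R/K}+R\delta'^2$. Therefore
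\begin{align}\label{nodust}
\lim_{\delta'\to0}\ \sup_t\int_{\{x<X(t),\ u<\delta'\}}u^2\,dx=0 .
\end{align}

\emph{Step 3. The action is minimal.} Choose $t_n\to+\infty$ with $\mathcal D(t_n)\to0$. On the flank $W(u)\geq-|q|$, so \eqref{q} shows that $W\geq0$ on $[0,a]$. Completing the square as in Bogomolny's inequality, we get for all $t$
\begin{align}\label{bog}
\E(t)=\E_0+\frac12\int_{-\infty}^{X(t)}\Big(u_x-\sqrt{2W(u)}\Big)^2dx,\qquad \E_0=\int_0^a\sqrt{2W(y)}\,dy .
\end{align}
We claim that $\E(t_n)\to\E_0$. The set $\{u\geq\delta'\}$ has measure at most $C\delta'^{-2}$, and the integrand in \eqref{bog} is at most $2|q|$. So this set contributes $o(1)$ at time $t_n$. On the rest of the flank the integrand is at most $u_x^2+Cu^2$. There, \eqref{q} bounds $u_x(t_n,\cdot)$ uniformly, so that $\int u_x^2\leq C\delta'$. The term $\int u^2$ is small by \eqref{nodust}. This proves the claim.

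By Lemma \ref{lm:crest}, $\E$ is nondecreasing, and by \eqref{bog} it is at least $\E_0$. Hence $\E\equiv\E_0$. This means that $u_x=\sqrt{2W(u)}$ on the flank, at all times.

\emph{Step 4. Conclusion.} Since $c>0$, the function $\sqrt{2W}$ is Lipschitz on $[0,\ell]$ and positive on $(0,\ell]$, for a small admissible $\ell$. By uniqueness for this differential equation, $u>0$ on $\{x<X_\ell(t)\}$, and so $u_x>0$ there. As $q\equiv0$ on this set, \eqref{laws} gives $v=0$, and then $u_t+cu_x=0$.

The function $z=u_t+cu_x$ solves $z_t+z_{xxx}+(f'(u)z)_x=0$. It vanishes on an open set which meets every line $\{t=t_0\}$. By Theorem \ref{thm:uc}, $z\equiv0$, and $u$ is a soliton.
\end{proof}

\section{Emergence of solitons}\label{s:em}

We construct a limit of translates of $u$ which satisfies Assumption NR, using Krylov--Bogoliubov averaging and the ergodic theorem.

\begin{proof}[Proof of Theorem \ref{thm:emergence}]
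Assume that the first alternative fails. Then $\norm{u(T_k)}_{L^2(x>\veps T_k)}$ stays away from zero for some $\veps>0$ and some sequence $T_k\to\infty$. Let $\phi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\veps/2]$ and to $1$ on $[\veps,\infty)$. Identity \eqref{kato} with the weight $\phi(x/T_k)$ gives
\begin{align}\label{flux}
\liminf_k\ \frac1{T_k}\int_0^{T_k}\!\!\int J(u)\,\phi'(x/T_k)\,dx\,dt>0 .
\end{align}

\emph{Step 1. An invariant measure.} Extend $u$ by $u(0)$ for $t<0$. Let $\Omega$ be the closure of its space-time translates for the topology of locally uniform convergence. It is a compact metrizable space. On $\Omega\setminus\{0\}$ consider the measures
\[
\nu_k=\frac1{T_k}\int_0^{T_k}\!\!\int\phi'(x/T_k)\,\delta_{u(t+\cdot,x+\cdot)}\,dx\,dt .
\]
On a compact subset of $\Omega\setminus\{0\}$, the $L^2$ norm over some fixed rectangle is bounded below. By conservation of mass, the $\nu_k$ are therefore bounded on compact sets. A subsequence converges vaguely to a Radon measure $\nu$. A fixed translation changes the integral of a compactly supported continuous function by $O(1/T_k)$, so $\nu$ is invariant under translations.

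The times $t\leq T_k^{1/2}$ do not contribute to $\nu$. Hence each $U\in\supp\nu$ is a limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$ and $x_n\geq\veps t_n/2$. In particular $U$ is a solution on $\R$, with the same $H^1$ bound as $u$. By Theorem \ref{thm:main}, it suffices to find $U\in\supp\nu$ satisfying Assumption NR.

Let $\omega\in C_c^\infty(\R^2)$ be nonnegative, with integral $1$. The integrals of $\iint\omega(U^2+U_x^2)$ against $\nu_k$ are bounded. The functional $\iint\omega U_x^2$ is nonnegative and lower semicontinuous. The functional $\iint\omega(Uf(U)-F(U))$ is continuous. It is bounded by $C\sup_{\supp\omega}|U|\iint\omega U^2$, so its integral passes to the vague limit. From \eqref{flux} we deduce
\begin{align}\label{flux2}
\int\Big(\iint\omega(U^2+U_x^2)\Big)d\nu<\infty,\qquad\int\Big(\iint\omega J(U)\Big)d\nu>0 .
\end{align}

\emph{Step 2. A typical solution.} For $U\in\supp\nu$, let $M(U)=\int U^2dx>0$, and define the center $y_U(t)$ by $\int U(t,x)^2\tanh(x-y_U(t))\,dx=0$. Each such $U$ is, in a unique way, a spatial translate of an element of $\Omega_0=\{U\in\supp\nu:\ y_U(0)=0\}$. Invariance in $x$ gives $\nu=\nu_0\otimes dy$ for a measure $\nu_0$ on $\Omega_0$. Invariance in $t$ shows that $\nu_0$ is preserved by the recentered flow $U\mapsto U(t+\cdot,y_U(t)+\cdot)$, which also preserves $M$. By Fubini's theorem, \eqref{flux2} becomes
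\[
\int\norm{U(0)}_{H^1}^2\,d\nu_0<\infty,\qquad\int\Big(\int J(U(0))\,dx\Big)d\nu_0>0 .
\]
For small $m>0$, the invariant set $\{M\geq m\}$ has finite measure, and the second integral over it is positive. Let $r_R(t)=\int_{|x-y_U(t)|>R}U(t)^2dx$. By Birkhoff's theorem and monotone convergence in $R$, there is $U$ such that
\begin{align}\label{birk}
\lim_{T\to\pm\infty}\frac1T\int_0^T\!\!\int J(U)\,dx\,dt=\bar J>0,\qquad\lim_{R\to\infty}\ \lim_{T\to\pm\infty}\frac1T\int_0^Tr_R(t)\,dt=0 .
\end{align}

\emph{Step 3. This solution does not radiate.} By symmetry we only consider $t\to+\infty$. For $\psi$ smooth with bounded derivatives and for $\Lambda\geq1$, identity \eqref{kato} and the $H^1$ bound give
\begin{align}\label{speed}
\Big|\frac d{dt}\int U^2\psi(x/\Lambda)\,dx\Big|\leq\frac C\Lambda .
\end{align}
So for $0\leq t\leq T$, the mass outside $[-KT,KT]$ is at most $C/K+o(1)$ as $T\to\infty$.

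Choose a smooth weight $\psi_T$, rescaled from a fixed one, with $\psi_T(x)=x$ on $[-KT,KT]$, $0\leq\psi_T'\leq1$, and $\psi_T'=0$ outside $[-2KT,2KT]$. Since $J(U)\leq CU^2$,
\[
\int J(U)\psi_T'\,dx\geq\int J(U)\,dx-C\int_{|x|>KT}U^2dx .
\]
Also $\int U(0)^2\psi_T=o(T)$. Fixing $K$ large, we get from \eqref{kato} and \eqref{birk} that
\begin{align}\label{adv}
\int U(T)^2\psi_T\,dx\geq\bar JT\qquad\text{for large }T.
\end{align}

Let $0<\gamma<\bar J/(8K)$. By \eqref{birk}, there is $R$ such that, for all large $t$, the interval $[t,(1+\gamma)t]$ contains a time $T$ with $r_R(T)\leq\gamma$. At this time the left-hand side of \eqref{adv} is at most $M(U)(y_U(T)+R)_++2K\gamma T$. Hence $y_U(T)\geq3\eta T$ for large $t$, where $\eta=\bar J/(5M(U))$ does not depend on $\gamma$. The mass in $x<2\eta t$ at time $T$ is therefore at most $\gamma$. Applying \eqref{speed} between $t$ and $T$ with $\Lambda=\eta t$, we obtain
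\[
\limsup_{t\to+\infty}\int_{x<\eta t}U(t)^2\,dx\leq\gamma+C\gamma/\eta .
\]
Letting $\gamma\to0$ gives Assumption NR.
\end{proof}

\appendix
\section{}

\subsection{Oscillatory integrals}
Let $k\geq2$, and suppose that $|\phi^{(k)}|\geq\mu>0$ on an interval $I$. Van der Corput's lemma \cite[Chapter VIII]{St93} and the sublevel set estimate \cite{CCW99} state that
\begin{align}\label{vdc}
\Big|\int_Ie^{i\phi}\beta\Big|\leq C_k\mu^{-1/k}\big(\norm\beta_{L^\infty}+\norm{\beta'}_{L^1}\big),\qquad\big|\{x\in I:\ |\phi|\leq\delta\}\big|\leq C_k(\delta/\mu)^{1/k}.
\end{align}
For $\kappa\in C_c^\infty((1,2))$ and real $p,p'$ with $|p|\geq1$, it follows that
\begin{align}\label{cubic}
\Big|\int\kappa(\tau)e^{i(p\tau+p'\tau^3)}d\tau\Big|\leq
\begin{cases}C|p|^{-1/2}&\text{in all cases},\\ C_m|p|^{-m}\ \text{ for every }m&\text{if }|p'|\geq|p|.\end{cases}
\end{align}
Indeed, the phase is nonstationary if $|p'|\leq|p|/24$ or $|p'|\geq|p|$. In the remaining case its second derivative is at least $|p|/4$ in absolute value.

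We also use the stationary phase formula \cite[Theorem 7.7.5]{Ho83}. Suppose that $\phi$ has a single critical point $x_0$ near $\supp\beta$, and that it is nondegenerate. Then, as $\mu\to+\infty$,
\[
\int e^{i\mu\phi}\beta=\Big(\frac{2\pi}{\mu|\phi''(x_0)|}\Big)^{1/2}e^{i\mu\phi(x_0)+i\frac\pi4\operatorname{sgn}\phi''(x_0)}\beta(x_0)+O(\mu^{-1}).
\]
The remainder is uniform when $\phi$ and $\beta$ stay bounded in $C^\infty$, the support of $\beta$ stays in a fixed interval, and $|\phi''|$ is bounded below on that interval.

\subsection{Unique continuation}

\begin{theorem}[Saut--Scheurer \cite{SS87}]\label{thm:uc}
Let $z$, $r_0$, $r_1$ be smooth on $\R^2$, with $z_t+z_{xxx}+r_1z_x+r_0z=0$. If $z$ vanishes on an open set $O$, then it vanishes on every line $\{t=t_0\}$ which meets $O$.
\end{theorem}

\end{document}
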